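\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Deformation classes of complex structures]
{Infinitely many deformation classes of complex structures on compact Lie
groups and products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

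\begin{abstract}
Compact Lie groups of even dimension are complex manifolds, and Loeb,
Manjar\'{\i}n and Nicolau obtained many non-invariant complex structures on
them from Abelian actions. We prove that $\SU(3)$, $\SU(5)$, $S^3\times S^3$
and, more generally, every even-dimensional product of groups $\SU(m)$ with
$2\le m\le 5$ and of spheres of odd dimension at least three, carries
infinitely many complex structures no two of which are deformation equivalent.
They are homotopic to each other as almost complex structures, and none of them
can be deformed to a homogeneous one.

The new structures are orbit spaces of Abelian actions on branched coverings.
We tell them apart by proving that their automorphism group, a compact complex
torus, survives with its isotropy groups in every deformation in the large. No
K\"ahler or algebraic hypothesis is made on the deformation.
\end{abstract}

\maketitle

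\section{Introduction}

The products of two odd-dimensional spheres \cite{CE} and the compact Lie groups
of even dimension \cite{Sam,Wang} are among the oldest examples of non-K\"ahler
complex manifolds. Their classical complex structures are homogeneous, and there
are many others. Loeb and Nicolau \cite{LN} constructed a large family on
products of spheres by means of holomorphic flows. Loeb, Manjar\'{\i}n and
Nicolau \cite{LMN} treated a semisimple group $\mathrm K$ by embedding it in
$\mathrm{G/U}$, where $\mathrm G$ is its complexification and $\mathrm U$ is
maximal unipotent, transversely to the orbits of an Abelian group. The small
deformations of the homogeneous structures were described by Akao \cite{Akao}
and by Ishida and Kasuya \cite{IK}. Structures of other kinds were found on
products of spheres by Brieskorn and Van de Ven \cite{BV}, and on
$S^3\times S^3$ by Tsuji \cite{Tsuji}.

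These results leave open the first global question about such a manifold: is
every complex structure on it a deformation of a homogeneous one, and if not,
how many deformation classes are there? Infinitely many are known on
$S^1\times S^{4k-1}$ for $k>1$ \cite{Morita}, and on the six-dimensional torus
(cf.\ \cite{Cat}), where they are detected by the underlying almost complex
structure. This cannot work for $S^3\times S^3$ or $\SU(3)$, which have only
finitely many homotopy classes of almost complex structures. One has to follow a
complex structure through arbitrary deformations, without the compactness
theorems of K\"ahler geometry. We know of no earlier complex structure on a
compact simple Lie group which has been shown to lie outside the classes of the
invariant ones. A similar question is raised in \cite{LR} for the recently
discovered complex structures on $S^6$.

In this article we answer the question for the basic simply connected examples.
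Let $V_k(\C^m)$ be the Stiefel manifold of unitary $k$-frames in $\C^m$. Our
main result, Corollary~\ref{cor:main}, reads as follows. {\em Let $M$ be an
even-dimensional product of manifolds $V_k(\C^m)$ with $1\le k\le 4$ and $k<m$.
Then $M$ admits infinitely many complex structures which are homotopic as almost
complex structures and pairwise not deformation equivalent. None of them is
deformation equivalent to a homogeneous structure or to one of the structures of
\cite{LMN}.} Since $V_1(\C^m)=S^{2m-1}$ and $V_{m-1}(\C^m)=\SU(m)$, this covers
all the simply connected Calabi--Eckmann manifolds, and all the even-dimensional
simply connected compact Lie groups whose simple factors are of type $A$ and
rank at most four. The other simple types are not reached (see
Remark~\ref{rem:limits}).

The principal step is the rigidity theorem of Section~2. It concerns
$2$-connected manifolds on which a compact complex torus acts with a quotient
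orbifold of general type. Under some numerical conditions on the branch divisor,
we prove that the action persists in the whole deformation class. The closest
earlier result is the theorem of Catanese \cite{Cat} on deformations in the
large of principal torus bundles over curves. His argument uses $1$-forms, which
are absent here. The difficulty is that the periods of the action could
degenerate, or its generators acquire poles, on a special fibre. We exclude the
first possibility by means of the cohomology jump loci of line bundles, and the
second one by integrating pluricanonical forms.

In Section~3 we construct manifolds to which the theorem applies. We use the
Abelian actions of \cite{LMN}, after replacing $\mathrm{G/U}$ by a covering
branched along many hypersurfaces with distinct prime multiplicities. The use of
coprime multiplicities goes back to Brieskorn's spheres (cf.\ \cite{BV}) and is
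systematic in Koll\'ar's work on Seifert bundles \cite{Kollar}. In Section~4 we
show that the resulting manifold is diffeomorphic to $M$ when the primes satisfy
a congruence. This combines framed surgery with an idea from Zabrodsky's study
of the genus of an $H$-space \cite{Zab}.

\section{Deformations in the large of torus actions}

By a \emph{family} we mean a proper holomorphic submersion
$\pi:\cX\to C$ with connected fibres $X_t$. Two compact complex manifolds are
\emph{deformation equivalent} when a finite chain of families over the unit disc
$\Delta$ leads from one to the other. Allowing arbitrary connected complex
spaces as bases gives the same relation. By Kuranishi's theorem \cite{Kur}, each
class is open in the space of complex structures on a closed manifold, so
different classes lie in different connected components of that space. We write
$\Theta_X$ for the tangent sheaf, $\omega_X$ for the canonical bundle and
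$\kappa(X)$ for the Kodaira dimension.

Let $A$ be a compact complex torus of dimension $r\geq1$ acting holomorphically
and effectively on a compact connected complex manifold $X$ of dimension $n+r$.
We denote by $\mathfrak a$ its Lie algebra and by $T$ the underlying real torus.
Every finite-dimensional holomorphic representation of a compact complex torus
is trivial. It follows that $A$ fixes all pluricanonical forms and that the
isotropy groups are finite. Each orbit has a neighbourhood $A\times_\Gamma B$,
where $B$ is a ball in a representation of the isotropy group $\Gamma$.

Suppose that each $\Gamma$ is a product of groups of roots of unity acting on
separate coordinates of $B$. Then $Y=X/A$ is a complex manifold of dimension
$n$. Let $q:X\to Y$ be the projection. The non-free orbits lie over a normal
crossing divisor $D=D_1+\dots+D_N$ with smooth components. We have
$q^*D_j=p_jE_j$ with $E_j$ smooth, where the \emph{multiplicity} $p_j\ge2$ is
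the order of the isotropy group at a general point of $E_j$. Contraction with a
basis of $\mathfrak a$ shows that, for $m$ divisible by all the $p_j$,
\begin{equation}\label{canonical}
\omega_X^{m}\cong q^*\Big(\omega_Y^{m}\otimes
\cO_Y\big(\textstyle\sum_j m(1-1/p_j)D_j\big)\Big).
\end{equation}

\begin{defn}\label{def:adm}
We call $X$ \emph{admissible} if it is $2$-connected, it carries an action as
above, and the following conditions hold.
\begin{enumerate}[\bf (I)]
\item The classes $[D_j]$ span $H^2(Y,\Q)$, and
$c_1(\omega_Y)+\sum(1-1/p_j)[D_j]$ is a linear combination of them in which all
the coefficients are positive rational numbers.
\item There are classes $a_1,\dots,a_s\in H^2(Y,\Z)$, each of which is the class
of at least $n+1$ components of $D$, such that $(a_1+\dots+a_s)^n>0$.
\item $H^1(Y,\cO_Y)=0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:rigid}
Let $X$ be admissible and let $X'$ be deformation equivalent to $X$. Then
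$\Aut^0(X)=A$, the group $A'=\Aut^0(X')$ is a compact complex torus, and $X'$ is
admissible for its action. Moreover there is a diffeomorphism $X\to X'$ which is
equivariant with respect to an isomorphism of real tori $A\to A'$.
\end{thm}

\begin{cor}\label{cor:rigid}
Deformation equivalent admissible manifolds have the same multiplicities. An
admissible manifold is not deformation equivalent to any manifold whose
automorphism group has real dimension greater than $2r$.
\end{cor}

\begin{proof}[Proof of the Corollary]
The multiplicities can be read from the differentiable action of $\Aut^0$, and
this group has real dimension $2r$.
\end{proof}

The proof of the theorem takes up the rest of this section. The first two lemmas
concern a single manifold.

\begin{lem}\label{lem:big}
Suppose that $X$ satisfies the requirements of Definition~\ref{def:adm} except
perhaps {\rm (III)}. Then {\rm (III)} holds if and only if $\kappa(X)\ge n$. In
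that case $H^0(X,\Theta_X)=\mathfrak a$, and $h^0(X,\omega_X^m)\ge cm^n$ for some
$c>0$ and all sufficiently divisible $m$.
\end{lem}

\begin{proof}
Assume (III), so that a line bundle on $Y$ is determined by its Chern class.
Since $n+1$ components of $D$ have no common point, each $a_i$ is the class of a
globally generated line bundle. By (II) the product of these bundles is big. By
(I) the $\Q$-divisor class $c_1(\omega_Y)+\sum(1-1/p_j)[D_j]$ is then big, and
(\ref{canonical}) gives the estimate. In particular $\kappa(X)\geq n$.

Conversely, if $\kappa(X)\ge n$ there are quotients $y_1,\dots,y_n$ of
pluricanonical forms with $dy_1\wedge\dots\wedge dy_n\not\equiv0$. They are
$A$-invariant, so $Y$ is Moishezon. As $Y$ is simply connected, (III) follows.

Finally let $v$ be a holomorphic vector field. Its complex flow preserves the
function $s\mapsto\int_X|s|^{2/m}$ on $H^0(X,\omega_X^m)$, whose level sets are
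bounded. By Liouville's theorem the flow acts trivially on this space (cf.\
\cite[\S14]{Ueno}). Hence $v(y_i)=0$ for all $i$, so $v$ is tangent to the
general orbit of $A$, and therefore to every orbit. Its coefficients in a basis
of $\mathfrak a$ are holomorphic functions on $X$, hence constants.
\end{proof}

Since $X$ is $2$-connected, $e\mapsto\exp(2\pi\ii e)$ identifies $H^1(X,\cO_X)$
with $\Pic(X)$. For $x\in X$ let $o_x:A\to X$ be the orbit map.

\begin{lem}\label{lem:pic}
Let $X$ be admissible. Then $b_2(Y)=2r$ and the following hold.
\begin{enumerate}[\bf (a)]
\item The map $o_x^*:H^1(X,\cO_X)\to H^1(A,\cO_A)$ is an isomorphism independent
of $x$. It embeds $\Pic(Y)$ as a subgroup of finite index of the lattice
$H^1(A,\Z)$.
\item If $o_x^*e\notin H^1(A,\Z)$, all the cohomology groups of
$\exp(2\pi\ii e)$ vanish.
\item If $F\in\Pic(Y)$ and $\chi(Y,F)\ne0$, some cohomology group of $q^*F$ is
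non-zero.
\end{enumerate}
\end{lem}

\begin{proof}
The local model $A\times_\Gamma B$ shows that $R^kq_*\Q$ is the constant sheaf
$H^k(A,\Q)$ and that $R^kq_*\cO_X=H^k(A,\cO_A)\otimes\cO_Y$. As $X$ is
$2$-connected, the Leray spectral sequence gives $H^2(Y,\Q)\cong H^1(A,\Q)$.
Together with (III), it also shows that $o_x^*$ is injective and independent of
$x$. The map $q^*$ is injective on $\Pic(Y)$, which has rank $2r$ by (I) and
(III). A bundle $q^*F$ is trivial on the orbits, so its class is sent into
$H^1(A,\Z)$. Thus the image of $o_x^*$ contains a full lattice, and (a) follows.

A non-trivial element of $\Pic^0(A)$ has no cohomology. So in case (b) all the
direct images of $\exp(2\pi\ii e)$ by $q$ vanish. For (c), let $k$ be the least
integer with $H^k(Y,F)\ne0$. Since the sheaves $R^jq_*\cO_X$ are free, the
spectral sequence gives $H^k(X,q^*F)=H^k(Y,F)$.
\end{proof}

\begin{lem}\label{lem:family}
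Let $\cX\to C$ be a family over a connected Riemann surface, and let $T$ act on
$\cX$ by biholomorphisms preserving each fibre. Suppose that the Lie algebra of
$T$ is mapped onto a complex subspace of $H^0(X_t,\Theta_{X_t})$ for every $t$,
and that one fibre is admissible for this action. Then the fibres are
equivariantly diffeomorphic, the quotients $Y_t=X_t/T$ form a family, and every
fibre satisfies the requirements of Definition~\ref{def:adm} except perhaps
{\rm (III)}.
\end{lem}

\begin{proof}
An invariant Ehresmann connection gives the equivariant diffeomorphisms. The
orbits are the leaves of a holomorphic foliation of $\cX$. Near the orbit of a
point with isotropy group $\Gamma$, the space $\cX/T$ is the quotient by
$\Gamma$ of an invariant holomorphic transversal, on which $\Gamma$ can be
linearized. The complex representation of the finite group $\Gamma$ so obtained
is unchanged by parallel transport, by continuity. Hence $\cX/T$ is smooth over
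$C$, and the branch divisors form a relative normal crossing divisor. The
classes occurring in (I) and (II) are therefore locally constant.
\end{proof}

\begin{prop}\label{prop:open}
Let $\cX\to\Delta$ be a family with an admissible fibre $X=X_{t_0}$. Over some
disc $U$ centred at $t_0$ the action of $T$ extends as in
Lemma~\ref{lem:family}, and all the fibres are admissible.
\end{prop}

\begin{proof}
The representation of $A$ on $H^1(X,\Theta_X)$ is holomorphic
\cite[\S4.1]{Akh}, hence trivial. Construct the Kuranishi family of $X$ with a
$T$-invariant Hermitian metric. The construction is then equivariant (cf.\
\cite{Cath,Doan}): the $(0,1)$-form $\varphi(\sigma)$ defining the complex
structure attached to $\sigma\in H^1(X,\Theta_X)$ satisfies
$g_*\varphi(\sigma)=\varphi(g\sigma)=\varphi(\sigma)$ for $g\in T$. So $T$ acts
on the Kuranishi family, holomorphically and preserving each fibre. By
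completeness it acts on $\cX$ over some $U$.

After shrinking $U$, Lemma~\ref{lem:big} and semicontinuity give
$h^0(X_t,\Theta_{X_t})\le r$. The Lie algebra of $T$ has real dimension $2r$ and
injects into this space, so it fills it. Lemma~\ref{lem:family} applies, and
(III) holds near $t_0$ by semicontinuity.
\end{proof}

From now on $\pi:\cX\to\Delta$ and $U$ are as in the proposition, and
$\omega$ denotes the relative canonical bundle. Differentials are taken along
the fibres. We have to propagate the action from $U$ to the whole base.

\begin{lem}\label{lem:coord}
For each $b\in\Delta$ there are an integer $m>0$ and sections $s_0,\dots,s_n$ of
$\omega^m$ on $\cX$ such that $s_0\not\equiv0$ on $X_b$ and the functions
$y_i=s_i/s_0$ satisfy $dy_1\wedge\dots\wedge dy_n\not\equiv0$ on $X_b$. In
particular $\kappa(X_b)\geq n$.
\end{lem}

\begin{proof}
Let $W_m\subset H^0(X_b,\omega^m)$ be the space of restrictions of global
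sections. The sheaf $\pi_*\omega^m$ is locally free and globally generated, and
its fibre at $b$ injects into $H^0(X_b,\omega^m)$. So $\dim W_m$ is its rank.
For $t\in U$ outside a countable set this rank equals $h^0(X_t,\omega^m)$ for
every $m$. Hence $\dim W_m\geq cm^n$ for sufficiently divisible $m$.

We now use Siegel's argument. Let $k$ be the largest rank of the meromorphic
maps defined by the $W_m$. Choose $m$ and $s_0,\dots,s_k\in W_m$ realizing it,
and a point $x$ at which the $s_i/s_0$ are holomorphic with independent
differentials and $s_0(x)\neq0$. For $s\in W_{lm}$, the maximality of $k$ shows
that $s/s_0^l$ is, near $x$, a holomorphic function of these $k$ functions. If
$s\ne0$, its order of vanishing at $x$ is $O(l)$. Indeed the volume of its
divisor for a Gauduchon metric is proportional to $l$, and it bounds the
multiplicity by Lelong's inequality. Therefore $\dim W_{lm}=O(l^k)$, and
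$k\ge n$.
\end{proof}

Over $U$ the divisors $E_j\subset X_t$ sweep out smooth hypersurfaces
$\cE_j^U$.

\begin{lem}\label{lem:divisors}
There is a finite surjective map $C\to\Delta$ from a connected Riemann surface,
with a section over a smaller disc $U$, such that each $\cE_j^U$ is the part
lying over this section of an irreducible hypersurface $\cE_j$ of
$\cX\times_\Delta C$.
\end{lem}

\begin{proof}
Take sections as in Lemma~\ref{lem:coord} and put
$\sigma=s_0^{2n+1}dy_1\wedge\dots\wedge dy_n$. This is a non-zero holomorphic
section of a vector bundle on $\cX$. Over $U$ the $y_i$ are functions on the
quotients $Y_t$, and $dq$ has rank less than $n$ along $E_j$. So $\sigma$
vanishes on $\cE_j^U$, whether or not $s_0$ does. Hence $\cE_j^U$ is contained
in an irreducible hypersurface $Z_j$ of $\cX$.

Let $\widetilde Z_j\to C_j\to\Delta$ be the Stein factorization of its
normalization. The hypersurface $\cE_j^U$ is a connected component of the part
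of $\widetilde Z_j$ over $U$, and it has connected fibres. So it determines a
section $U\to C_j$. Let $C$ be the normalization of the irreducible component of
$C_1\times_\Delta\dots\times_\Delta C_N$ which contains the product of these
sections. We take for $\cE_j$ the component containing $\cE_j^U$ of the image of
$\widetilde Z_j\times_{C_j}C$ in $\cX\times_\Delta C$.
\end{proof}

We replace the family by its pull-back to $C$, still denoted
$\pi:\cX\to C$, and regard $U$ as a disc in $C$. The conclusion of
Lemma~\ref{lem:coord} holds at every point of $C$. Number the components so that
$[D_1],\dots,[D_{2r}]$ is a basis of $H^2(Y,\Q)$. Since $C$ is an open Riemann
surface and the fibres are $2$-connected, $H^2(\cX,\Z)=0$. So we can write
$$
\cO_{\cX}(p_j\cE_j)=\exp(2\pi\ii e_j),\qquad e_j\in H^1(\cX,\cO_{\cX}),
\qquad j=1,\dots,2r.
$$
The sheaf $R^1\pi_*\cO_{\cX}$ has no torsion, because
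$\pi_*\cO_{\cX}\to H^0(X_t,\cO_{X_t})=\C$ is onto for every $t$. It has rank $r$
by Lemma~\ref{lem:pic}, so it is a trivial bundle of rank $r$ on $C$. Fix a
basis $\varepsilon_1,\dots,\varepsilon_r$ of it in
$H^0(C,R^1\pi_*\cO_\cX)=H^1(\cX,\cO_\cX)$. Each $e_j$ becomes a holomorphic map
$C\to\C^r$.

\begin{prop}\label{prop:lattice}
For every $t\in C$ the vectors $e_1(t),\dots,e_{2r}(t)$ are linearly independent
over $\R$.
\end{prop}

\begin{proof}
The line bundles $\mathcal L_{t,z}=\exp(2\pi\ii\sum z_a\varepsilon_a)|_{X_t}$
depend holomorphically on $(t,z)\in C\times\C^r$. By Grauert's semicontinuity
theorem the set
$$
J=\{(t,z)\,:\,H^k(X_t,\mathcal L_{t,z})\ne0\ \text{ for some }k\}
$$
is a closed analytic subset of $C\times\C^r$. For $t\in U$ the $\varepsilon_a$
restrict to a basis of $H^1(X_t,\cO_{X_t})$, so the fibre of $J$ over $t$ is
discrete by Lemma~\ref{lem:pic}(b).

For $\lambda\in\Z^{2r}$ and $t\in U$ put
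$\chi(\lambda)=\chi(Y_t,\cO(\sum\lambda_jD_j))$. By the Riemann--Roch theorem
this is a polynomial of degree at most $n$ which does not depend on $t$. It is
not zero, by (II). If $\chi(\lambda)\ne0$, Lemma~\ref{lem:pic}(c) shows that the
graph of $t\mapsto\sum\lambda_je_j(t)$ lies in $J$ over $U$, and therefore over
all of $C$. It is an irreducible component of $J$, since $J$ has discrete fibres
over $U$. Different $\lambda$ give different graphs, by Lemma~\ref{lem:pic}(a).
The irreducible components of $J$ form a locally finite collection.
Consequently, for each $t\in C$ and each bounded subset of $\C^r$, only finitely
many $\lambda$ with $\chi(\lambda)\ne0$ have $\sum\lambda_je_j(t)$ in that
subset.

On the other hand, $\chi$ takes a non-zero value on every translate of
$\{0,\dots,n\}^{2r}$. If the $e_j(t)$ satisfied a real linear relation,
infinitely many $\lambda$ with $\chi(\lambda)\ne0$ would lie within a bounded
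distance of the line of $\R^{2r}$ spanned by that relation. For these $\lambda$
the vectors $\sum\lambda_je_j(t)$ would be bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
It suffices to extend the action of $T$ from $U$ to $C$, as in
Lemma~\ref{lem:family}. Indeed every fibre will then be admissible by Lemmas
\ref{lem:family}, \ref{lem:coord} and \ref{lem:big}, and the last of these
identifies $T$ with its group $\Aut^0$.

\smallskip
\noindent\emph{A map to a family of tori.}
The complex linear relations among $e_1(t),\dots,e_{2r}(t)$ form a subbundle $R$
of rank $r$ of $C\times\C^{2r}$. Choose a holomorphic $r\times2r$ matrix on $C$
whose rows are a basis of $R$, and let $c_1(t),\dots,c_{2r}(t)\in\C^r$ be its
columns. By Proposition~\ref{prop:lattice} we have
$R_t\oplus\overline{R_t}=\C^{2r}$. So the $c_j(t)$ are independent over $\R$ for
every $t$. Let $B_t$ be the quotient of $\C^r$ by the lattice they span.

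On a sufficiently fine open covering of $\cX$, choose cocycles
$e_{j,\alpha\beta}$ representing the $e_j$, and equations $\phi_{j,\alpha}$ of
$p_j\cE_j$ with
$\phi_{j,\alpha}=\exp(2\pi\ii e_{j,\alpha\beta})\phi_{j,\beta}$. By the choice of
the $c_j$ there are holomorphic maps $g_\alpha$ with values in $\C^r$ such that
$\sum_jc_j\,e_{j,\alpha\beta}=g_\alpha-g_\beta$. The local expressions
$$
\zeta=\frac1{2\pi\ii}\sum_{j=1}^{2r}c_j\log\phi_{j,\alpha}-g_\alpha
$$
then define a holomorphic map over $C$ from the complement of
$\cE=\cE_1\cup\dots\cup\cE_{2r}$ to the family of tori $B_t$. The components
$\eta_1,\dots,\eta_r$ of $d\zeta$ are meromorphic relative $1$-forms on $\cX$
with poles only on $\cE$. Notice that $\cE$ contains no fibre.

Let $t\in U$ and $x\in X_t\setminus\cE$, and let $A_t$ be the complex torus
acting on $X_t$. Pulled back to $A_t$ by $o_x$, the expression
$e_{j,\alpha\beta}-(\log\phi_{j,\alpha}-\log\phi_{j,\beta})/2\pi\ii$ is an
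integer cocycle. Its class $n_j\in H^1(T,\Z)$ is the element $o_x^*e_j(t)$ of
Lemma~\ref{lem:pic}(a). So the $n_j$ are independent, and they do not depend on
$x$ or $t$. The map $\zeta\circ o_x:A_t\to B_t$ acts on the first homology group
by $\gamma\mapsto\pm\sum n_j(\gamma)c_j(t)$. It is therefore a translate of an
isogeny which does not depend on $x$. This isogeny identifies $A_t$ with
$\C^r/\Lambda_t$, where
$$
\Lambda_t=\Big\{\sum\lambda_jc_j(t)\,:\,\lambda\in\Lambda\Big\}
$$
for a fixed subgroup $\Lambda\subset\Z^{2r}$ of finite index $\delta$. The same
formula defines a lattice $\Lambda_t$ for every $t\in C$.

\smallskip
\noindent\emph{Meromorphic extension of the action.}
Take $y_1,\dots,y_n$ as in Lemma~\ref{lem:coord}, for any $b$, and put
$$
\Omega=dy_1\wedge\dots\wedge dy_n\wedge\eta_1\wedge\dots\wedge\eta_r.
$$
Over $U$ the $y_i$ are invariant and the $\eta_a$ restrict to a coframe on the
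general orbit, so $\Omega\not\equiv0$. Thus the equations $dy_i(w_a)=0$ and
$\eta_{a'}(w_a)=\delta_{aa'}$ define meromorphic vector fields $w_1,\dots,w_r$ on
$\cX$, tangent to the fibres. Over $U$ they are the generators of the action of
$\C^r/\Lambda_t$. In particular they do not depend on the choice of the $y_i$,
and they have no poles over $U$. As $\pi$ is proper, their polar divisor is a
union of fibres lying over a discrete set $\Sigma\subset C$.

By analytic continuation on the connected surface $C\setminus\Sigma$, the $w_a$
commute, they are tangent to $\cE$, and $\Lambda_t$ acts trivially through their
flow. So $A_t=\C^r/\Lambda_t$ acts on $X_t$ for every $t\notin\Sigma$. This
action fixes the pluricanonical forms and satisfies $\zeta(gx)=\zeta(x)+g$.
Hence its isotropy groups outside $\cE$ have order at most $\delta$.

\smallskip
\noindent\emph{Absence of poles.}
Let $b\in C$, let $t$ be a local coordinate centred at $b$, and choose the $s_i$
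and $y_i$ of Lemma~\ref{lem:coord} for this point. Then $\Omega$ has no pole
along $X_b$. Let $k\ge0$ be its order of vanishing along $X_b$, and write
$s_0=h\,\Omega^m$.

Near a general point of $X_b$ we can find a holomorphic section $\sigma(y,t)$ of
the map $(y_1,\dots,y_n,t)$, with $y$ in a fixed ball $B\subset\C^n$ and $t$
small, which avoids $\cE$ and on which $|h|\geq c|t|^{-km}$ for some $c>0$. For
small $t\ne0$ consider the map
$$
B\times A_t\longrightarrow X_t,\qquad (y,g)\longmapsto g\cdot\sigma(y,t).
$$
Its fibres have at most $\delta$ points. It pulls $s_0$ back to
$h(\sigma(y,t))(dy\wedge dz)^m$, where $z$ is the standard coordinate on $\C^r$.
Therefore
$$
\int_{X_t}|s_0|^{2/m}\ \geq\ c'\,|t|^{-2k}\operatorname{vol}(\C^r/\Lambda_t)
$$
with $c'>0$ independent of $t$. When $t\to0$ the left-hand side stays bounded,
and the volume on the right has a positive limit because $\Lambda_b$ is a
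lattice. So $k=0$. The $dy_i$ and $\eta_a$ then form a coframe at the general
point of $X_b$, and the $w_a$ have no pole along $X_b$.

Thus $\Sigma$ is empty. Letting $\xi\in\R^{2r}/\Lambda\cong T$ act through the
flow of the $w_a$ at time $\sum\xi_jc_j(t)\in\C^r$, we obtain the required
extension.
\end{proof}

\section{A geometric construction of admissible manifolds}

In this section and the next one, $M$ is an even-dimensional product of Stiefel
manifolds $V_k(\C^m)$ with $1\le k\le4$ and $k<m$. The sum of the integers $k$
over the factors is then an even number $2r$, and $\dim M\ge6$. We shall
construct admissible manifolds which are branched coverings of $M$ and have its
cohomology ring.

Consider first one factor. Using the Hermitian metric, we describe its points as
systems of $\lceil k/2\rceil$ orthonormal vectors $u_i$ and $\lfloor k/2\rfloor$
orthonormal covectors $v_j$ with $v_j(u_i)=0$. If we only ask the $u_i$ and the
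$v_j$ to be linearly independent, the tuples
$$
(u_1,\ u_1\wedge u_2;\ v_1,\ v_1\wedge v_2),
$$
in which the undefined entries are omitted, form a principal $(\C^*)^k$-bundle
over a flag manifold. The Stiefel manifold is the subset on which all the
entries have norm one. For $k=m-1$ this is the embedding
$\mathrm K\subset\mathrm{G/U}$ of \cite{LMN}.

Taking the product over the factors, we get a principal bundle $Q_0\to Y$ with
group $H_0=(\C^*)^{2r}$ over a flag manifold $Y$ of some dimension $n$. It
contains $M$ as a reduction to the compact torus of $H_0$. Each entry of the
tuple lies in a tautological line bundle on $Y$. Let $F_1,\dots,F_{2r}$ be the
duals of these bundles. They form a basis of $\Pic(Y)=H^2(Y,\Z)$, their product
is ample, and $\omega_Y^{-1}=\bigotimes F_i^{\,k_i}$ with $k_i>0$.

If $F_i$ does not come from a factor $S^3=V_1(\C^2)$, we put
$\widehat F_i=F_i$. If it does, we put $\widehat F_i=F_i\otimes F_{i'}$, where
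$F_{i'}$ corresponds to the vector $u_1$ of some other factor. Each
$\widehat F_i$ is globally generated and maps $Y$ onto a variety of dimension at
least two.

Fix an integer $\nu$ greater than $n$ and than all the $2k_i$. Choose $\nu$
general sections of each $\widehat F_i$, and one non-zero section of each $F_i$
which comes from a factor $S^3$. Call all these sections $f_1,\dots,f_N$. By
Bertini's theorem their zero divisors $D_j$ are smooth and irreducible, and
$D=\sum D_j$ has normal crossings. We regard $f_j$ as a function on $Q_0$ which
transforms under $H_0$ by a character $\chi_j$. This character is primitive.

Now let $p_1,\dots,p_N$ be distinct primes, and set
\begin{align*}
Q&=\{(x,w)\in Q_0\times\C^N\,:\,w_j^{p_j}=f_j(x)\ \text{ for all }j\},\\
H&=\{(h,z)\in H_0\times(\C^*)^N\,:\,z_j^{p_j}=\chi_j(h)\ \text{ for all }j\}.
\end{align*}
The variety $Q$ is smooth because $D$ has normal crossings, and $H$ acts on it
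with quotient $Y$. Since the $p_j$ are distinct and the $\chi_j$ are primitive,
the character group of $H$ has no torsion. Hence $H\cong(\C^*)^{2r}$. It is a
covering of $H_0$ with kernel $\prod\mu_{p_j}$, where $\mu_p$ denotes the group
of $p$-th roots of unity. Let $T$ be its maximal compact subgroup.

In the common Lie algebra of $H$ and $H_0$ we fix a complex subspace
$\mathfrak l$ of dimension $r$ which is transverse to the Lie algebra of $T$, as
in \cite[\S3]{LMN}. The subgroup $L=\exp\mathfrak l\cong\C^r$ satisfies
$H=T\times L$. So each orbit of $L$ in $Q$ meets the closed manifold
\begin{equation}\label{defX}
X=\{(x,w)\in M\times\C^N\,:\,w_j^{p_j}=f_j(x)\ \text{ for all }j\}
\end{equation}
transversely and at exactly one point. In this way $X=Q/L$ becomes a complex
manifold, on which the compact complex torus $A=H/L\cong T$ acts. We denote by
$\varpi:X\to M$ the projection, which has degree $d=p_1\cdots p_N$.

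\begin{thm}\label{thm:construction}
The complex manifold $X$ is admissible, with multiplicities $p_1,\dots,p_N$. The
graded rings $H^*(X,\Z)$ and $H^*(M,\Z)$ are isomorphic.
\end{thm}

Recall from \cite{Borel} that $H^*(V_k(\C^m),\Z)$ is an exterior algebra on
classes $x_{2m-2k+1},\dots,x_{2m-1}$ indexed by their odd degrees. Their
pull-backs are primitive generators of the cohomology of $\SU(m)$. The
projections which forget some vectors of the frame satisfy the hypothesis of the
Leray--Hirsch theorem, with exterior generators for the fibre and the base
together giving exterior generators for the total space.

The key to the theorem is that the chosen branch divisors create no homology.
Since $f_j$ is equivariant and $D_j$ is smooth, the set
$P_j=\{x\in M:f_j(x)\in\R_{\ge0}\}$ is a hypersurface with boundary.

\begin{lem}\label{lem:page}
For each $j$ there is a system of exterior generators of $H^*(M,\Z)$ such that
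one of them restricts to zero on $P_j$, and $H^*(P_j,\Z)$ is the exterior
algebra on the restrictions of the others.
\end{lem}

\begin{proof}
The function $f_j$ factors through a projection $M\to S$, where $S$ is one of
the three manifolds below. By the Leray--Hirsch theorem it is enough to prove
the statement for $S$ and the set $P=\{f_j>0\}\subset S$.

\textbf{(a)} $S=S^{2m-1}$ and $f_j$ is a non-zero linear form. Then $P$ is
contractible.

\textbf{(b)} $S=S^3\times S^{2m-1}$ and $f_j$ is a bilinear form of rank two.
The projection $P\to S^3$ is a fibre bundle with contractible fibres. So the
class coming from the first factor restricts to a generator of $H^3(P,\Z)$. The
class coming from the second factor restricts to zero if $m>2$. If $m=2$, it
does so after subtracting a multiple of the first class.

\textbf{(c)} $S=V_2(\C^m)$ with $m\ge4$, and $f_j=\beta(u_1,u_2)$ for an
alternating form $\beta$ of maximal rank. (The case of covectors is the same.)
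The Gram--Schmidt process multiplies $\beta(u_1,u_2)$ by a positive number. So
$P$ is a deformation retract of the set of all pairs of vectors with
$\beta(u_1,u_2)>0$. By means of $u_1$ this set fibres over
$\C^m\setminus\ker\beta$ with convex fibres. If $m$ is even, it follows that
$u_1:P\to S^{2m-1}$ is a homotopy equivalence. Then $x_{2m-1}$ restricts to a
generator and $x_{2m-3}$ to zero. If $m$ is odd, let $\C^{m-1}$ be the
orthogonal complement of $\ker\beta$. The inclusion of $P\cap V_2(\C^{m-1})$ in
$P$ is a homotopy equivalence, and $x_{2m-3}$ restricts to the class of the same
name on $V_2(\C^{m-1})$. By the even case, $x_{2m-3}$ restricts to a generator
on $P\simeq S^{2m-3}$, while $x_{2m-1}$ restricts to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
The manifold $M$ is the quotient of $X$ by $\prod\mu_{p_j}$. This group acts
trivially on cohomology, since it lies in the connected group $T$. By the
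transfer, $\varpi^*$ is an isomorphism after inverting $d$. In the same way the
cohomology of $X$, localized at $p=p_j$, is that of the cyclic covering
$$
M'=\{(x,w)\in M\times\C\,:\,w^p=f_j(x)\}.
$$
The group $\mu_p$ acts trivially on $H^*(M',\Z)$, and $M'$ has the Betti numbers
of $M$.

The subset $P'=\{w\ge0\}$ of $M'$ is mapped homeomorphically onto $P_j$. Since
$\chi_j$ is primitive, there is a circle action $\rho_\theta$ on $M$ with
$f_j\circ\rho_\theta=e^{\ii\theta}f_j$. The action
$(x,w)\mapsto(\rho_{p\theta}x,e^{\ii\theta}w)$ identifies $M'\setminus P'$ with
the product of the interior of $P'$ by an open interval. By
Lemma~\ref{lem:page} and Poincar\'e duality, $H_c^*(M'\setminus P',\Z)$ is
torsion free. The same lemma shows that $H^*(M',\Z)\to H^*(P',\Z)$ is onto, as
this already holds on the image of $H^*(M,\Z)$. So the sequence
$$
0\to H_c^*(M'\setminus P',\Z)\to H^*(M',\Z)\to H^*(P',\Z)\to0
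$$
is exact, and $H^*(M',\Z)$ is torsion free.

The generator of $H^*(M,\Z)$ which vanishes on $P_j$ comes from
$H_c^*(M\setminus P_j,\Z)$. The preimage of $M\setminus P_j$ in $M'$ consists of
$p$ copies of it, permuted by $\mu_p$. So the pull-back of that generator is the
sum of the $p$ translates of a class $y$, that is, it equals $py$. The product
of $y$ and of the pull-backs of the other generators is a generator in top
degree, because $M'\to M$ has degree $p$. These classes therefore span an
exterior algebra which has full rank and on which the intersection pairing is
unimodular. Hence it is all of $H^*(M',\Z)$.

We have proved that, at every prime, the localization of $H^*(X,\Z)$ is an
exterior algebra with generators in the same degrees as those of $M$. So
$H^*(X,\Z)$ and its module of indecomposables are free Abelian groups. Lifting a
basis of the indecomposables, we obtain the isomorphism
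$H^*(X,\Z)\cong H^*(M,\Z)$.

We turn to the fundamental group. Let $D'\subset D$ be the union of the
components given by sections of the bundles $F_i$ coming from factors $S^3$.
Then $Y\setminus D'$ is a product of flag manifolds and affine lines, so it is
simply connected. Let $S\subset Y$ be a general linear section of dimension two
($S=Y$ if $n=2$). By the Lefschetz theorem for quasi-projective manifolds
\cite{GM}, $\pi_1(S\setminus D)=\pi_1(Y\setminus D)$ and
$\pi_1(S\setminus D')=1$. The other components of $D$ cut out on $S$ smooth
irreducible curves of positive self-intersection, and $D\cap S$ has normal
crossings. In this situation Nori's theorem \cite[Proposition~3.27]{Nori} says
that the kernel of $\pi_1(S\setminus D)\to\pi_1(S\setminus D')$ is Abelian. So
$\pi_1(Y\setminus D)$ is Abelian. The complement of a divisor in $X$ is a
$T$-bundle over $Y\setminus D$, and hence $\pi_1(X)$ is solvable. As
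$H_1(X,\Z)=H_2(X,\Z)=0$, the manifold $X$ is $2$-connected.

The isotropy group of $(x,w)$ is the product of the $\mu_{p_j}$ for which
$w_j=0$, and it acts on the corresponding coordinates $w_j$. So the action is of
the kind considered in Section~2, with quotient $Y$, branch divisor $D$ and
multiplicities $p_j$. Condition (III) holds for a flag manifold, and (II) holds
with $a_i=c_1(\widehat F_i)$. The $[D_j]$ span $H^2(Y,\Q)$, since every $F_i$ is
the class of some $D_j$. Finally
$$
c_1(\omega_Y)=-\sum_i k_i\,c_1(\widehat F_i)+\sum_{\widehat F_i\neq F_i}k_i\,c_1(F_{i'}).
$$
We distribute the term $-k_i\,c_1(\widehat F_i)$ equally among the $\nu$
components chosen in $|\widehat F_i|$. Since $k_i/\nu<1/2\le1-1/p_j$, this
gives (I).
\end{proof}

\section{Construction of non-equivalent structures}

It remains to identify the differentiable manifold $X$. We keep track of stable
framings, which will also control the almost complex structure.

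The tangent bundle of $Q_0$ is stably trivial as a complex bundle. Indeed, the
tangent bundle of a factor of $Y$ is differentiably a sum of bundles of
homomorphisms between distinct graded pieces of the tautological flag. On $Q_0$
all these pieces but one become trivial line bundles, and the remaining one
becomes stably trivial. Fix a stable complex trivialization of $TQ_0$. Through
the splitting $TQ_0|_M=TM\oplus\mathfrak l$ it gives a stable framing of $M$.
The equations (\ref{defX}) then give a stable framing of $X$. The isomorphism of
complex bundles
$$
TX\oplus\mathfrak l\oplus\C^N\cong\varpi^*(TQ_0|_M)\oplus\C^N
$$
shows that the stable almost complex structure of the complex manifold $X$ is
the one induced by this framing.

\begin{thm}\label{thm:diffeo}
There is an integer $\ell>0$, depending only on $M$, with the following
property. If all the primes $p_j$ are congruent to $1$ modulo $\ell$, then there
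is a diffeomorphism $X\to M$ which preserves the stable framings up to homotopy.
\end{thm}

Let $\Omega(M)$ be the bordism group of maps to $M$ from closed stably framed
manifolds of dimension $\dim M$. It is finitely generated, and the kernel of the
degree map $\Omega(M)\to\Z$ is its torsion subgroup. Let $\ell_0\ge3$ be a
multiple of the order of that subgroup. From now on $x_1,\dots,x_{2r}$ denote
the standard exterior generators of $H^*(M,\Z)$ recalled in Section~3, numbered
consecutively, and $n_i$ denotes the degree of $x_i$.

\begin{lem}\label{lem:modify}
There is a positive multiple $\ell$ of $\ell_0$, depending only on $M$, with the
following property. Let $Z$ be a closed stably framed manifold of dimension
$\dim M$, let $g:Z\to M$ be a map, and let $y_i\in H^{n_i}(Z,\Z)$. Then there is
a map $h:Z\to M$ such that
$$
h^*x_i=g^*x_i+\ell y_i\quad\text{for all }i,\qquad
[Z,h]-[Z,g]\in\ell_0\,\Omega(M).
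$$
\end{lem}

\begin{proof}
Let $\iota$ denote the generator of the top cohomology of a sphere. We use two
results of Serre \cite[Chapter~V]{Serre}. First, if $x_i$ belongs to the factor
$V_k(\C^m)$, there is a map $S^{n_i}\to\SU(m)$ which pulls the corresponding
primitive class back to $b_i\iota$ with $b_i>0$. Composing it with the action of
$\SU(m)$ on that factor, we get a map
$$
\alpha_i:S^{n_i}\times M\to M,\qquad
\alpha_i^*x_j=1\times x_j+\delta_{ij}b_i\,\iota\times1,
$$
which is the identity on $\{*\}\times M$. Second, a cohomology class of odd
degree on a finite complex has a positive multiple which is induced by a map to
a sphere. We apply this to the fundamental class on a finite skeleton of
$K(\Z,n_i)$ of dimension greater than $\dim M$. It gives $b_i'>0$, independent
of $Z$ and $y_i$, and a map $\varphi_i:Z\to S^{n_i}$ with
$\varphi_i^*\iota=b_i'y_i$.

Put $\ell=\ell_0\prod b_ib_i'$, and let $\psi_i$ be a based self-map of
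$S^{n_i}$ of degree $\ell/b_ib_i'$. Define $h_0=g$ and
$h_i=\alpha_i\circ(\psi_i\circ\varphi_i,h_{i-1})$. Then $h=h_{2r}$ has the
required effect on cohomology.

The framed bordism group of $S^{n_i}\times M$ is the direct sum of that of
$\{*\}\times M$ and of the kernel of the projection to $M$. The map
$\psi_i\times\mathrm{id}$ acts as the identity on the first summand, and as
multiplication by $\deg\psi_i$ on the second. The first component of
$[Z,(\varphi_i,h_{i-1})]$ is $[Z,h_{i-1}]$. Applying $\alpha_i$, we see that
$[Z,h_i]-[Z,h_{i-1}]$ is divisible by $\deg\psi_i$, and hence by $\ell_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
Let $\ell$ be given by the lemma. Consider the equations
$$
w_j^{p_j}=(1-\tau)f_j(x)+\tau,\qquad 0\le\tau\le1,
$$
on $M\times\C^N\times[0,1]$. They have a compact set of solutions. After a small
perturbation away from $\tau=0,1$, they define a framed bordism over $M$ between
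$X$ and $d$ copies of $M$. On each copy the normal framing is given by a
constant complex matrix. Hence
\begin{equation}\label{bordism}
[X,\varpi]=d\,[M,\mathrm{id}]\quad\text{in }\Omega(M).
\end{equation}

By Theorem~\ref{thm:construction}, $H^*(X,\Z)$ is an exterior algebra on classes
$z_i$ of degree $n_i$. Write
$$
\varpi^*x_i=\sum_ja_{ij}z_j+\theta_i
$$
with $\theta_i$ decomposable. The matrix $(a_{ij})$ has one diagonal block for
each degree, and its determinant is $\pm\deg\varpi=\pm d$. So the determinant of
each block is, up to sign, a product of some of the $p_j$. In particular it is
congruent to $\pm1$ modulo $\ell$. Since
$\mathrm{SL}_k(\Z)\to\mathrm{SL}_k(\Z/\ell)$ is onto, there is a matrix
$(a'_{ij})$ with the same block structure which is invertible over $\Z$ and
congruent to $(a_{ij})$ modulo $\ell$. The classes
$x_i'=\sum a'_{ij}z_j+\theta_i$ are exterior generators of $H^*(X,\Z)$, and they
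are congruent to the $\varpi^*x_i$ modulo $\ell$.

Lemma~\ref{lem:modify} gives a map $h:X\to M$ with $h^*x_i=x_i'$. It is a
homotopy equivalence, as both manifolds are simply connected. By the same lemma,
(\ref{bordism}) and the congruence $d\equiv1$ modulo $\ell_0$, we have
$$
[X,h]-[M,\mathrm{id}]=\ell_0\,\gamma\quad\text{for some }\gamma\in\Omega(M).
$$
As $\deg h=\pm1$ and $\ell_0\ge3$, it follows that $\deg h=1$ and that $\gamma$
has degree zero. So $\gamma$ is a torsion element and $\ell_0\gamma=0$.

There is thus a stably framed cobordism $W$ from $X$ to $M$, with a map
$W\to M\times[0,1]$ of degree one which is a homotopy equivalence on the
boundary. The target is simply connected, and its dimension is odd and at least
seven. So there is no surgery obstruction \cite[Chapter~II]{Browder}: framed
surgeries in the interior turn $W$ into an $h$-cobordism. By Smale's theorem
\cite{Smale} this cobordism is a product, and the resulting diffeomorphism
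preserves the stable framings up to homotopy.
\end{proof}

\begin{exam}
For $M=\SU(3)$ the construction starts from
$$
M=\{(u,v)\in S^5\times S^5\,:\,u_1v_1+u_2v_2+u_3v_3=0\},
$$
where the indices now denote coordinates, and $Y$ is the flag threefold. We may
take any $\nu\ge5$. The manifold $X$ is obtained by adjoining roots of $\nu$
general linear forms in $u$ and of $\nu$ general linear forms in $v$. When the
orders of the roots are distinct primes congruent to $1$ modulo $\ell$, we get a
complex structure on $\SU(3)$ of Kodaira dimension three. Its identity component
of automorphisms is an elliptic curve.

An isomorphism between two such structures induces an isomorphism between the
pairs $(Y,D)$. Since $\Aut(Y)$ has dimension eight, varying the linear forms
gives at least $4\nu-8$ moduli. So the moduli space of complex structures on
$\SU(3)$ has connected components of arbitrarily large dimension.

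For $M=\SU(2)\times\SU(2)$ we have $Y=\mathbb P^1\times\mathbb P^1$. The divisor
$D$ consists of curves of bidegree $(1,1)$ and of one line of each ruling. Here
no congruence is needed, since a closed $2$-connected $6$-manifold with $b_3=2$
is diffeomorphic to $S^3\times S^3$ \cite{Wall}.
\end{exam}

\begin{cor}\label{cor:main}
Let $M$ be an even-dimensional product of Stiefel manifolds $V_k(\C^m)$ with
$1\le k\le4$ and $k<m$. Then $M$ admits infinitely many complex structures which
are homotopic as almost complex structures and pairwise not deformation
equivalent. None of them is deformation equivalent to a homogeneous complex
manifold or, when $M$ is a Lie group, to one of the structures of \cite{LMN}.

In particular this holds for $\SU(3)$, for $\SU(5)$, for every even-dimensional
product of groups $\SU(m)$ with $2\le m\le5$, and for
$S^{2a+1}\times S^{2b+1}$ with $a,b\ge1$.
\end{cor}

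\begin{proof}
By Dirichlet's theorem there are infinitely many different sets of $N$ primes
congruent to $1$ modulo $\ell$. By Theorems \ref{thm:construction} and
\ref{thm:diffeo}, each of them is the set of multiplicities of an admissible
complex structure on $M$. Corollary~\ref{cor:rigid} shows that no two of these
structures are deformation equivalent.

All of them induce the same stable almost complex structure. Put $\dim M=2e$ and
$\Gamma_j=\mathrm{SO}(2j)/\mathrm U(j)$. The fibrations
$\Gamma_j\to\Gamma_{j+1}\to S^{2j}$ show that $\pi_i(\Gamma_\infty,\Gamma_e)$
vanishes for $i<2e$ and has order at most two for $i=2e+1$. As
$H^{2e-1}(M,\Z)=0$, obstruction theory shows that a stable almost complex
structure comes from at most two homotopy classes of almost complex structures.
So infinitely many of our structures lie in a single homotopy class.

The automorphism group of a homogeneous complex structure on $M$ has real
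dimension at least $\dim M>2r$. If $M=\mathrm K$ is a Lie group, the structures
of \cite[\S4]{LMN} are induced by subgroups of $\mathrm H\times\mathrm H$ acting
on $\mathrm{G/U}$, where $\mathrm H$ is a Cartan subgroup of $\mathrm G$. The
maximal compact subgroup of $\mathrm H\times\mathrm H$ commutes with these
actions and preserves $\mathrm K$. So it acts holomorphically on $\mathrm K$,
with finite kernel, and it has dimension $4r$. In both cases the second part of
Corollary~\ref{cor:rigid} applies.
\end{proof}

\begin{rem}\label{rem:limits}
The restriction $k\le4$ comes from Lemma~\ref{lem:page}. To make the quotient of
general type we need branch divisors which are positive in every direction of
the flag manifold. For $\SU(m)$ with $m\ge6$ this involves Grassmannians of
$3$-planes, for whose hyperplane sections we have no substitute for that lemma.
We do not know whether these groups, or the simple groups of the other types,
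have infinitely many deformation classes of complex structures when their
dimension is even.
\end{rem}

\end{document}
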